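\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Sk}{\mathcal S}
\newcommand{\CP}{\mathbb{CP}^2}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}

\title[Skein lasagna modules of homotopy $4$-spheres]{Khovanov skein lasagna modules of geometrically simply connected homotopy $4$-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a homotopy $4$-sphere admitting a handle decomposition without $1$-handles, or one without $3$-handles, has the same Khovanov skein lasagna module as $S^4$ over every field. Consequently, connected sum with such a sphere changes no Khovanov skein lasagna module, and every link whose $0$-surgery is a connected sum of copies of $S^1\times S^2$, one for each component, has the cabled Khovanov homology of the unlink. The proof combines a finite generation property of Rozansky's projectors with a doubling argument.
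\end{abstract}

\maketitle

\section{Introduction}
The Khovanov skein lasagna module, introduced by Morrison, Walker and Wedrich \cite{MWW}, extends Khovanov homology \cite{Kh1} to an invariant $\Sk_0^2(W;L)$ of a compact oriented smooth $4$-manifold $W$ with a link $L\subset\partial W$. Ren and Willis \cite{RW} showed that it distinguishes exotic compact $4$-manifolds. Since it is defined for homotopy $4$-spheres, one may hope to use it to disprove the smooth $4$-dimensional Poincar\'e conjecture. This extends the proposal of Freedman, Gompf, Morrison and Walker \cite{FGMW} to use Rasmussen's invariant for that purpose.

The known limits to this hope concern special constructions. Gluck twists of $S^4$ are detected neither by Rasmussen's invariant \cite{MMSW} nor by the skein lasagna module over $\Q$ \cite[Section~6.10]{RW}, and the latter is unchanged by Gluck twists in any $4$-manifold \cite{RSWWZ}. Nakamura \cite{Nak} ruled out the use of Rasmussen's invariant for a family of the $0$-surgery constructions of Manolescu and Piccirillo \cite{MP}. For surfaces, Ren and Zhan \cite{RZ} proved that Khovanov homology does not detect rim surgery.

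In the present work, we compute the entire skein lasagna module of every geometrically simply connected homotopy $4$-sphere, however it is constructed. We write $\emptyset$ for the class of the empty surface.

\begin{Thm}\label{thm:main}
Let $X$ be a homotopy $4$-sphere that admits a handle decomposition without $1$-handles, or one without $3$-handles. Then, for every field $\kk$,
\[
\Sk_0^2(X;\kk)\cong\kk\cong\Sk_0^2(S^4;\kk),
\]
with generator $\emptyset$.
\end{Thm}

It is an open problem whether every homotopy $4$-sphere satisfies this hypothesis; compare \cite[Problem~4.18]{Kirby}. It is also open whether all those that do are standard. They include the spheres built from potential counterexamples to the generalized Property~R conjecture \cite{GST}. They also include every sphere built as in \cite{MP} from a ribbon disk and a $0$-surgery homeomorphism, since a ribbon disk exterior has no $3$-handles.

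\begin{Cor}\label{cor:main}
The following hold over every field.
\begin{enumerate}[(1)]
\item If $X$ is as in Theorem~\ref{thm:main}, then $\Sk_0^2(W\#X;L)\cong\Sk_0^2(W;L)$ for every pair $(W,L)$. In particular, the skein lasagna module of a link in the boundary of the punctured $X$ is its ordinary Khovanov homology, up to the usual mirroring and regrading.
\item If $0$-surgery on a $g$-component link in $S^3$ gives $\#^g(S^1\times S^2)$, then the $0$-trace of the link has the same skein lasagna module as the $0$-trace of the unlink.
\end{enumerate}
\end{Cor}

The module in (2) is the cabled Khovanov homology of Manolescu and Neithalath \cite{MN}. It is invariant under handle slides, but by (2) it cannot disprove generalized Property~R.

Theorem~\ref{thm:main} follows from a lower bound and an upper bound. A \textit{$2$-handlebody} is a compact connected oriented $4$-manifold built from handles of index at most $2$.

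\begin{Thm}\label{thm:lower}
If $N$ is a $2$-handlebody with the integral homology of a point, then $\emptyset\neq0$ in $\Sk_0^2(N;\kk)$.
\end{Thm}

\begin{Thm}\label{thm:upper}
If $N$ is a contractible $2$-handlebody and $\widehat N=N\cup_\partial-N$ is its double, then $\Sk_0^2(\widehat N;\kk)$ is spanned by $\emptyset$.
\end{Thm}

Both proofs concern the Khovanov homology of cables of the attaching link of the $2$-handles. We call a class \textit{stable} if it lifts to the complex in which every cable carries a Rozansky projector. Stable classes are unaffected by crossing changes, so they see the attaching link only up to homotopy. The main point is that, when the $2$-handles cancel the $1$-handles homologically, the stable classes are the only ones that matter. No geometric cancellation is needed.

Several ingredients come from earlier work. The projectors are those of Rozansky \cite{Roz} and Willis \cite{Wil}. The use of eigenmaps of the full twist follows Elias and Hogancamp \cite{EH}, and we obtain these maps from Ren's calculation for torus links \cite{Ren}. The relation between meridional belts and projectors was discovered by Sullivan and Zhang \cite{SZ}. Doubling was used to study ribbon homology cobordisms in Floer theory in \cite{DLVW}. Enlarging a $1$-handlebody to a ball along disks that meet the surface is the device of the first proof in \cite{RZ}.

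Section~\ref{sec:prelim} collects the tools, and Section~\ref{sec:cables} proves the key algebraic statement. Theorems~\ref{thm:lower} and~\ref{thm:upper} are proved in Sections~\ref{sec:lower} and~\ref{sec:upper}, and Theorem~\ref{thm:main} is deduced at the end of Section~\ref{sec:upper}. Section~\ref{sec:general} discusses extensions and what remains open.

\section{Preliminaries}\label{sec:prelim}
\subsection{Skein lasagna modules}
Fix a field $\kk$. We give $Kh$ its usual bigrading $(h,q)$, so that a cobordism with $d$ dots has degree $(0,\chi-2d)$. The module $\Sk_0^2$ is built from a regrading of the Khovanov homology of the mirror link. To keep the usual conventions we work with $\Sk(W;L):=\Sk_0^2(-W;L;\kk)$. This is harmless, since our hypotheses do not depend on orientations.

Elements of $\Sk(W;L)$ are represented by \textit{fillings}. These are dotted oriented surfaces in the complement of some input balls, with a label in the Khovanov homology of each input link. The part of a filling inside a larger ball may be replaced by its evaluation. We suppress the framing of the surface, which only affects gradings and can be corrected at an input unknot labeled $1$. The framings mentioned below are the ones used to form cables.

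For a framed link $r=r_1\cup\dots\cup r_g$ and $k\in\Z_{\ge0}^g$, let $r(2k)$ be the cable with $2k_i$ alternately oriented copies of $r_i$. We use the following facts.

\begin{enumerate}[(S1)]
\item Juxtaposition gives $\Sk(W;L)\otimes\Sk(W')\cong\Sk(W\#W';L)$, and attaching a $4$-handle does not change $\Sk$ \cite{MN}.
\item Let $W'$ be obtained from $W$ by attaching $2$-handles along $r$. Every filling of $W'$ is isotopic to a filling of $W$ capped off by parallel cores. The summand of $\Sk(W')$ spanned by fillings that meet each cocore algebraically zero times is
\[
\bigoplus_k\Sk(W;r(2k))\Big/\big(bv\sim v,\ \ \psi_0v\sim0,\ \ \psi_1v\sim v\big).
\]
Here $b$ runs over the cobordisms that braid the parallel strands, and $\psi_0,\psi_1$ create two new strands bounding an annulus with zero dots or one dot. All these cobordisms are supported near $r$ \cite{MN,MaWW}.
\item We have $\Sk(S^2\times D^2)=\kk[A_0^{\pm1},A_1]$, with product given by parallel union. The core sphere represents $A_0$ when dotted and $A_1$ when undotted. With its orientation reversed it represents $A_0^{-1}$ and $-A_0^{-2}A_1$, respectively. See \cite[Theorem~1.2]{MN} and \cite[Section~2.1]{RSWWZ}.
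\end{enumerate}

We compute with Bar-Natan's complexes of dotted cobordisms \cite{BN}, which model the sign-corrected theory by \cite{BHPW}. Write $\Hom^{*}$ for bigraded homotopy classes of maps. For tangles $T,T'$ with the same $2n$ endpoints,
\[
\Hom^{h,q}(T,T')\cong Kh^{h,q+n}(\overline T\cup T').
\]
Applying a morphism $T\to T'$ inside a larger diagram is the same as inserting an input ball with the corresponding label. We call such maps \textit{local}. The Bar-Natan model will only be used to study kernels and images of homogeneous maps, so its sign ambiguities play no role.

\subsection{Projectors and eigenmaps}
A \textit{flat diagram} is a crossingless tangle without closed components, and its \textit{through-degree} is the number of arcs running from bottom to top. We write $TT'$ for $T$ stacked on $T'$, and $1=1_n$ for the identity tangle. All complexes are bounded above and have finitely many terms in each homological degree. A complex is \textit{built from} some others if it is homotopy equivalent to an iterated extension of them.

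We often use the following consequence of boundedness above: if inserting each term of a complex $C$ into a diagram gives a contractible complex, then so does inserting $C$.

For $n$ even, the \textit{Rozansky projector} $P=P_n$ is the bar resolution of Khovanov's arc algebra \cite{Kh2}, viewed as a complex of $(n,n)$-diagrams of through-degree zero in degrees $h\le0$ \cite{Roz,Wil}. It has a counit $P\to1$ whose cone $Q$ annihilates diagrams of through-degree zero on either side. In particular $Q_0\simeq0$. For a tangle $T$ with an even number of endpoints at each end, it follows that
\begin{equation}\label{eq:slide}
PT\simeq PTP\simeq TP,\qquad QT\simeq QTQ\simeq TQ.
\end{equation}
It also follows that $\Hom^*(P,Q)=0$. The space $\Hom^*(P,1)$ is the Hochschild cohomology of the arc algebra, and its part with $h=0$ is the center. Hence
\begin{equation}\label{eq:center}
\Hom^{0,0}(P,1)=\kk,\qquad \Hom^{h,q}(P,1)=0\ \text{ if $h<0$, or if $h=0$ and $q>0$}.
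\end{equation}

Let $F=F_n$ be the complex of the right-handed full twist on $n$ alternately oriented strands. The identity diagram occurs exactly once in $F_j$, as the lowest term. We denote its bidegree shift by $\mu_j$; the homological part of $\mu_j$ is $-\lfloor j^2/2\rfloor$.

\begin{Lem}\label{lem:eigen}
Let $0\le j\le n$ and $j\equiv n\pmod2$. Then $\Hom^{0,0}(F_n,\mu_j1_n)$ is one-dimensional. If $\alpha_j$ is a generator and $D$ is a flat diagram of through-degree at most $j$, then $\Cone(\alpha_j)D$ is equivalent to a bounded complex of through-degree less than $j$. It is contractible if $j\le1$.
\end{Lem}

\begin{proof}
Write $n=p+p'$ and $j=p-p'$. The space in question is dual to $Kh^{h_0,q_0}(T(n,n))$, where the torus link is positively oriented, $h_0=2pp'$ and $q_0=n^2+2pp'-2p$. Ren \cite[Theorem~2.1 and Corollary~2.2]{Ren} proves the following over $\Z$.
\begin{itemize}
\item This \textit{extremal} group is $\Z$.
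\item $Kh^{h_0,q}=0$ for $q<q_0$, and $Kh^{h_0+1,q}=0$ for $q\le q_0$.
\item For $p'>0$, the saddle $T(n-2,n-2)\sqcup\text{unknot}\to T(n,n)$ induces an isomorphism onto the extremal group.
\end{itemize}
The second item shows that the extremal group commutes with change of coefficients, so the first claim follows.

The dual of the saddle map is composition with a cup. Thus, under the isotopy $F_n\,\mathrm{cup}\simeq\mathrm{cup}\,F_{n-2}$, the map $\alpha_j$ on $n$ strands becomes a nonzero multiple of $\alpha_j$ on $n-2$ strands. If $D$ has through-degree $j$, write $D=D'D''$, where $D'$ has only cups and $D''$ has only caps. Then
\[
\Cone(\alpha_j)D\simeq D'\Cone(F_j\to\mu_j1_j)D''.
\]
The map $F_j\to\mu_j1_j$ is a nonzero multiple of the projection to the lowest term, so this cone has through-degree less than $j$. If $D$ has smaller through-degree there is nothing to prove.
\end{proof}

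For $n>0$ even, the lemma shows that $\alpha_0\colon FP\to P$ is an equivalence. It also shows that
\begin{equation}\label{eq:Z}
\Cone(\alpha_2)\Cone(\alpha_4)\cdots\Cone(\alpha_n)
\end{equation}
is equivalent to a bounded complex of through-degree zero. The same holds if each $\alpha_j$ is replaced by its power $\alpha_j^e\colon F^e\to\mu_j^e1$, since $\Cone(\alpha_j^e)$ is built from shifts of the complexes $F^i\Cone(\alpha_j)$.

Next, let $\beta=\beta_n$ be the complex of $n$ alternately oriented strands encircled by an unknot, which we call a \textit{belt}.

\begin{Lem}\label{lem:growth}
Let $n$ be even, let $d\ge\max(n,1)$, and put $w(h,q)=q-h-h/d$. There is a constant $c$ such that, for all $m\ge0$, each complex below is equivalent to a bounded complex of shifted flat diagrams whose shifts satisfy the stated bounds.
\[
\begin{array}{c|c|c}
&\text{all terms}&\text{terms of positive through-degree}\\\hline
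F^m&h\le c&h\le c-2m\\
F^{-m}&h\ge-c&h\ge2m-c\\
\beta^m&w\ge-m-c&w\ge-m+m/d-c
\end{array}
\]
\end{Lem}

\begin{proof}
Let $T$ be $F$, $F^{-1}$ or $\beta$. If $D=D'D''$ has through-degree $j$, then $T_nD\simeq D'T_jD''$. Applying this $m$ times, we build $T^m$ from terms indexed by sequences of flat diagrams of nonincreasing through-degree. The through-degree drops at most $n/2$ times, and these steps contribute a bounded shift. Every other step contributes the shift of an identity term in the minimal model of some $T_j$. For $F^{\pm1}$ this shift is $\mu_j^{\pm1}$, which gives the first two rows.

For $\beta_0$ the two shifts have $w=\pm1$. It remains to show that $w\ge-1+1/d$ on the identity terms of $\beta_j$ for $j\ge2$. Normalize the two resolutions of each crossing to lie in degrees $\pm(\frac12,\frac12)$. Scan the belt from left to right, one vertical strand at a time, discarding terms with a turnback at the top or bottom. Two partial diagrams occur. In the first, $\mathsf a$, the two loose ends on the right are joined to each other. In the second, $\mathsf b$, they are joined to the latest top and bottom endpoints. We start at $\mathsf a$. For one of the two standard diagrams of the belt, crossing the next strand replaces
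\[
\mathsf a\ \text{ by }\ \mathsf b(-1,-2)\to\mathsf b(0,0)\to\mathsf a(1,1),\qquad \mathsf b\ \text{ by }\ \mathsf b(-1,-1).
\]
The first of these is the usual complex of a clasp. Closing the belt turns $\mathsf b$ into $1_j$, and $\mathsf a$ into $1_j$ together with a circle.

Thus every identity term has $q-h\in\{-1,0,1\}$. If $q-h=1$ then $h=j$, and if $q-h=0$ then $|h|<j$. The belt is isotopic to its mirror image, so the shifts in its minimal model are symmetric under negation. Hence $q-h=-1$ forces $h=-j$ there. In all three cases $w\ge-1+1/d$.
\end{proof}

In particular, the map
\begin{equation}\label{eq:approx}
P\simeq F^mP\longrightarrow F^m
\end{equation}
has cone $F^mQ$, which is equivalent to a complex in degrees $h\le c-2m$. Its composite with $\alpha_0^m\colon F^m\to1$ is homotopic to the counit. This is the approximation of $P$ by twists from \cite{Roz}.

\subsection{Stable classes}
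Consider a cable of a framed link or tangle in which each component is either \textit{thin}, meaning a single strand, or \textit{thick}, meaning an even number of alternately oriented strands. There are two kinds of local maps of degree $(0,0)$.
\begin{itemize}
\item The \textit{twist map} $\alpha_0$ lowers the framing of a thick component by one.
\item The \textit{crossing change map} is $\alpha_0$ or $\alpha_1\colon F_{n+n'}\to1$, applied to two bundles of $n$ and $n'$ strands, at least one of them thick.
\end{itemize}
Every crossing change of an unoriented link is the removal of a right-handed full twist on two strands. So, up to a change of framings, the second map realizes any crossing change that involves a thick component.

\begin{Lem}\label{lem:flex}
Suppose that each thick component carries a projector of its own. The diagram may also contain further projectors, each placed across one or several thick bundles.
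\begin{enumerate}[(1)]
\item Removing one of the further projectors by its counit is an equivalence.
\item Twist maps and crossing change maps are equivalences.
\end{enumerate}
\end{Lem}

\begin{proof}
The cone of the map in (1) has $Q$ in place of that projector. It suffices to show that it is contractible after replacing the projector belonging to each thick component by a flat diagram of through-degree zero. This cuts each thick cable and caps off the new ends. Pull the caps along the cables, using Reidemeister moves and \eqref{eq:slide}. In the end no strand passes through $Q$, and $Q_0\simeq0$.

For (2), use (1) to place a projector on each thick bundle directly below the full twist. The twist then acts on a complex of through-degree $0$ or $1$, and Lemma~\ref{lem:eigen} applies.
\end{proof}

A class in the Khovanov homology of a cabled link is \textit{stable} if it lies in the image, under the counits, of the homology of the diagram with a projector on each thick component. Let $\tau$ be the twist map applied once to every thick component. By \eqref{eq:approx}, a class is stable exactly when it lies in the image of $\tau^s$ for all $s$. So the notion does not depend on the diagram.

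Local maps applied away from the projectors preserve stability. By Lemma~\ref{lem:flex}, twist maps and crossing change maps carry the stable classes \textit{onto} the stable classes.

\subsection{Blowing up}
In our conventions, blowing up means connected sum with $\CP$. Let $E$ be the exceptional sphere, with either orientation, and let $E^\bullet$ be $E$ with a dot. There are homogeneous functionals
\[
\varepsilon_0,\varepsilon_1\colon\Sk(\CP)\to\kk,\qquad\varepsilon_0(\emptyset)=1,\quad\varepsilon_1(E^\bullet)=1.
\]
Indeed, by (S2), the graded pieces containing $\emptyset$ and $E^\bullet$ are quotients of sums of the extremal groups in the proof of Lemma~\ref{lem:eigen}, with $j=0$ and $j=1$. The three facts quoted there show that these pieces are generated by $\emptyset$ and $E^\bullet$ and commute with change of coefficients. Over $\Z$ they are infinite cyclic by \cite[Section~1.6]{RW}.

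By (S1), these functionals turn a surface in a blown-up ball into a label for an input ball; compare \cite[Section~6.11]{RW}. We use this in two ways.

First, blow up a point of the product concordance of a thick component, cable the proper transform, and apply $\varepsilon_0$. This gives a local map $F\to1$ of degree $(0,0)$. It commutes with the cobordisms $b,\psi_0,\psi_1$ of (S2), because they slide along a tubular neighborhood of the proper transform. It is the identity on the empty cable. Hence it preserves the class of a union of dotted annuli bounding a cable of the unknot, and so it is nonzero. By Lemma~\ref{lem:eigen} we may take this map to be $\alpha_0$. Thus
\begin{equation}\label{eq:natural}
\tau\text{ commutes with }b,\psi_0,\psi_1,\text{ and is the identity on }Kh(\emptyset).
\end{equation}

Second, let $U=U_1\cup\dots\cup U_g\subset S^3$ be an unlink, and let $N_1\subset B^4$ be the exterior of its standard disks. This is a $1$-handlebody. The ball $B^4$ is obtained from $N_1$ by attaching canceling $2$-handles $\Delta_j\times D^2$, and the \textit{fibers} $\mathrm{pt}\times D^2$ are bounded by parallel copies of $U_j$. For a link $L$ in the exterior of $U$, let $L_m\subset S^3$ be obtained by inserting $m$ right-handed full twists along each $U_j$. Attaching the canceling handles with framings increased by $m$ gives another $4$-ball, in which a filling $\sigma$ of $(N_1,L)$ evaluates to a class
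\[
z_m(\sigma)\in Kh(L_m).
\]

\begin{Lem}\label{lem:fibers}
Let $z$ be the evaluation in $B^4$ of the union of $\sigma$ with some oriented fibers, at most $m$ in each canceling handle. Then $z$ is the image of $z_m(\sigma)$ under local maps supported near the disks in $S^3$ bounded by the $U_j$.
\end{Lem}

\begin{proof}
Blow up $m$ points on each $\Delta_j$, including its intersections with the given fibers, and replace those fibers by their proper transforms. The proper transform of a fiber is its connected sum with $E$. Apply $\varepsilon_1$ at the blow-ups on fibers and $\varepsilon_0$ at the others. Since $\varepsilon_1(E)=0$ for degree reasons, neck cutting shows that we recover $\pm z$.

On the other hand, the union of $N_1$ with a neighborhood of the proper transforms of the $\Delta_j$ is the ball used to define $z_m(\sigma)$. Its complement is $I\times S^3$ with $(+1)$-framed handles attached along $m$ parallel copies of each $U_j$. The surface in this complement consists of $I\times L_m$ and some cocores of these handles. It is a product away from the disks bounded by the $U_j$, so the functionals turn it into local maps.
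\end{proof}

\section{Cables running over $1$-handles}\label{sec:cables}
Throughout this section, $r=r_1\cup\dots\cup r_g$ is a framed link in the exterior of $U$ with
\begin{equation}\label{eq:lk}
\mathrm{lk}(r_i,U_j)=\delta_{ij}.
\end{equation}
Fix a cable $\Lambda=r(2k)$, all of whose components we regard as thick. A superscript $(t)$ means that the framings of all the $r_i$ have been increased by $t$.

Draw $r$ on a disk with $g$ holes, so that the disk bounded by $U_j$ appears as an arc from the $j$-th hole to the outer boundary. Place a \textit{handle box} across the strands of $\Lambda$ that meet this arc. Pull a short piece of each $r_i$ out across the outer boundary, and place a \textit{cable box} on it. Let $\Phi(C;T)$ be the complex obtained by putting $C$ in the handle boxes and $T$ in the cable boxes. Here $C$ and $T$ denote $g$-tuples, and symbols such as $P$ or $F^m$ denote the tuple having that entry in every box. For example, the homology of $\Phi(F^m;1)$ is $Kh(\Lambda_m)$.

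Let $\nu\colon1\to\beta^2$ create, in every cable box, two oppositely oriented belts bounding a dotted annulus. It has total degree $(0,-2g)$. Our goal is the following.

\begin{Prop}\label{prop:key}
Fix a bidegree $(h,q)$ and $l\in\Z_{\ge0}^g$.
\begin{enumerate}[(1)]
\item For all large $m$, the counit map $H^h\Phi(F^m;P)\to Kh^h(\Lambda_m)$ is injective.
\item For all large $t$ and $m$, the image of $\tau^t\colon Kh^h(\Lambda_m)\to Kh^h(\Lambda_m^{(-t)})$ consists of stable classes.
\item For all large $u$ and $m$, the image of $\nu^u\colon H^{h,q}\Phi(F^m;\beta^l)\to H^{h,q-2gu}\Phi(F^m;\beta^{l+2u})$ consists of stable classes. Here the belts are thin.
\end{enumerate}
\end{Prop}

\textbf{Step 1}: Polynomial operators on the projector.

Let $n>0$ be even. For $j=2,4,\dots,n$, compose a homotopy inverse of $\alpha_0\colon FP\to P$ with $\alpha_j\colon FP\to\mu_jP$. This gives a chain endomorphism $a_j$ of $P$ of positive even homological degree $j^2/2$. Replace $P$ by a stack of $n/2$ copies of itself, which is equivalent to $P$, and let each $a_j$ act on a different copy. Then the operators commute strictly, and any diagram containing projectors is a dg module over the polynomial ring on all their operators.

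For $e\ge1$, let $K_e$ be the Koszul complex of $a_2^e,\dots,a_n^e$ on $P$, that is, the stack of the homotopy fibers of these maps. For $n=0$ put $K_e=P$. There is a map $K_e\to P$, whose cone is equivalent to a complex in degrees $h\le n/2-2e$.

Since $\Cone(a_j)\simeq\Cone(\alpha_j)P$, removing projectors by their counits identifies $K_1$ with a shift of \eqref{eq:Z}. The complex $K_e$ is built from finitely many shifts of $K_1$. Hence \textit{every $K_e$ is equivalent to a bounded complex}.

\begin{Lem}\label{lem:fg}
Let $Y$ be obtained by inserting projectors into a diagram whose other pieces are bounded complexes, and let $Y'$ be a bounded complex with the same endpoints. Then $\Hom^*(Y,Y')$ is finitely generated over the polynomial ring on the operators of these projectors.
\end{Lem}

\begin{proof}
List the operators as $x_1,\dots,x_d$. Let $V_0$ be the complex of morphisms from $Y$ to $Y'$, and let $V_i$ be the cone of $x_i$ on $V_{i-1}$. These are dg modules that are bounded below. Up to a shift, $V_d$ is obtained from $V_0$ by replacing each projector by $K_1$, so $H(V_d)$ is finite-dimensional. The module $H(V_{i-1})/x_iH(V_{i-1})$ embeds in $H(V_i)$, and $x_i$ has positive degree. By descending induction and the graded Nakayama lemma, every $H(V_i)$ is finitely generated.
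\end{proof}

\textbf{Step 2}: The operators at the handles control those on the cables.

This is the only step of the proof that uses \eqref{eq:lk}.

\begin{Lem}\label{lem:finite}
For every $e\ge1$ and every tuple $T$ of bounded complexes, $\Phi(K_e;PT)$ has finite-dimensional homology.
\end{Lem}

\begin{proof}
Cut $\Phi(P;PT)$ open by deleting $T$. What remains is a complex $\Theta$ given by $g$ cabled arcs. Each arc has adjacent ends on the outer boundary and carries a projector at one end, and each handle box contains a projector. Let $\mathcal A_i$ be the polynomial ring on the operators of the $i$-th handle box, and let $x$ be an operator of the projector on the $i$-th arc. We claim that $x$ satisfies a monic polynomial over $\mathcal A_i$ in $\End^*(\Theta)$.

By Lemma~\ref{lem:flex}, we may remove the projectors from all handle boxes but the $i$-th, and we may change crossings and framings. These equivalences take place away from the boxes where $x$ and $\mathcal A_i$ act, so they commute with those operators. Fill in all holes but the $i$-th, so that the diagram lies in an annulus. Change crossings so that the arcs lie in separate layers and each arc is descending.

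Such a tangle in the thickened annulus is determined up to isotopy by the homotopy classes of its arcs. By \eqref{eq:lk}, it is isotopic to a crossingless tangle in which the $i$-th arc passes once through the handle box and the other arcs miss it.

Let $\Theta'$ be the complex of the layered diagram, with projectors only in the $i$-th handle box and at the end of the $i$-th arc. Attaching the other end projectors recovers $\Theta$, so it suffices to prove the claim in $\End^*(\Theta')$. Let $\Theta''$ be the same complex with only the projector in the handle box.

An isotopy in the thickened annulus consists of Reidemeister moves and of passing crossings, cups and caps through the handle box. By \eqref{eq:slide} and $F^{\pm1}P\simeq P$, we therefore have
\[
\Theta''\simeq P_{2k_i}\sqcup Y,
\]
where $Y$ is the bounded complex of the other arcs. In particular the counit $\Theta'\to\Theta''$ is an equivalence. Since $\Hom^*(P,Q)=0$, we obtain isomorphisms
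\[
\End^*(\Theta')\cong\Hom^*(\Theta',1\sqcup Y)\cong\Hom^*(\Theta'',1\sqcup Y).
\]
They are $\mathcal A_i$-linear for the action on the source. The last module is finitely generated over $\mathcal A_i$ by Lemma~\ref{lem:fg}. As $\mathcal A_i$ is Noetherian, the submodule spanned by $1,x,x^2,\dots$ is finitely generated too, which proves the claim.

By Lemma~\ref{lem:fg}, the graded dual of $H\Phi(P;PT)$ is finitely generated over the operators of all the boxes. By the claim, it is finitely generated over those of the handle boxes alone. The dual of $\Phi(K_e;PT)$ is the Koszul complex of the $e$-th powers of these operators. Its homology is finitely generated and is killed by a power of each operator, so it is finite-dimensional.
\end{proof}

\textbf{Step 3}: Proof of Proposition~\ref{prop:key}.

The maps $K_e\to P\to F^m$ give maps
\begin{equation}\label{eq:compare}
\Phi(K_e;T)\longrightarrow\Phi(F^m;T),
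\end{equation}
natural in $T$. For fixed $T$ and $h$, they are isomorphisms on $H^h$ once $e$ and $m$ are large. To see this, change one handle box at a time, and use the degree bounds in Step~1, Lemma~\ref{lem:growth} and \eqref{eq:approx}. Fix $e$ so that this holds for $T=1$, $P$ and $\beta^l$ and for all large $m$. Write $\Gamma(T)=\Phi(K_e;T)$.

(1) It suffices to show that $\Gamma(P)\to\Gamma(1)$ is injective on homology. In each nonempty cable box put
\[
Z=\prod_{j=2,4,\dots,2k_i}\Cone\big(\alpha_j^f\colon\mu_j^{-f}F^f\to1\big).
\]
This is equivalent to a complex of through-degree zero, so $\Gamma(PZ)\to\Gamma(Z)$ is an equivalence.

The cone of the inclusion $1\to Z$ is built from powers of $F$, each shifted up in homological degree by at least $2f-c$, with $c$ independent of $f$. Since $PF\simeq P$, the cone of $\Gamma(P)\to\Gamma(PZ)$ is built from copies of $\Gamma(P)$ with the same shifts. By Lemma~\ref{lem:finite}, $H\Gamma(P)$ is finite-dimensional. So for large $f$ the map $H\Gamma(P)\to H\Gamma(PZ)\cong H\Gamma(Z)$ is injective for degree reasons. It factors through $H\Gamma(1)$, which proves (1).

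For (2) and (3), let $\Gamma'(T)$ be the cone of $\Gamma(PT)\to\Gamma(T)$. Let $D$ be one of the finitely many tuples of flat diagrams. Then $H\Gamma'(D)$ is finite-dimensional, by Lemma~\ref{lem:finite} and the boundedness of $K_e$. It vanishes if every entry of $D$ has through-degree zero. Take $d\ge\max(1,2k_1,\dots,2k_g)$. Lemma~\ref{lem:growth} gives a constant $c$ such that
\begin{align*}
H\Gamma'(F^{-t})&\ \text{ is supported in homological degrees at least }2t-c,\\
H\Gamma'(\beta^{l+2u})&\ \text{ is supported where }w\ge-2gu+2u/d-c.
\end{align*}
Thus $H^h\Gamma'(F^{-t})=0$ for large $t$. Since $w(h,q-2gu)=w(h,q)-2gu$, also $H^{h,q-2gu}\Gamma'(\beta^{l+2u})=0$ for large $u$.

Now take a class as in (2) or (3), and lift it along \eqref{eq:compare} to $H\Gamma(1)$ or $H\Gamma(\beta^l)$. By this vanishing, its image under $\tau^t$ or $\nu^u$ comes from $H\Gamma(PF^{-t})$ or $H\Gamma(P\beta^{l+2u})$. Applying \eqref{eq:compare} again shows that the image of the original class is stable.\qed

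\section{The lower bound}\label{sec:lower}
We prove Theorem~\ref{thm:lower}. Write $N$ as a $1$-handlebody $N_1$ with $2$-handles attached along $r$. Since $N$ is acyclic, we may slide and reorient the $2$-handles so that \eqref{eq:lk} holds.

Suppose that $\emptyset=0$ in $\Sk(N)$. Then $\emptyset$ is a finite sum of the relations in (S2), which we may take in homological degree zero. They involve cables $r(2k)$ for $k$ in some finite set $I$ containing $0$. The evaluation $z_m$ commutes with $b,\psi_0,\psi_1$. So, for every $m$, the element $1\in Kh(\emptyset)$ is a sum of such relations in
\[
\bigoplus_{k\in I}Kh^0\big(r(2k)_m\big).
\]

Choose $t$ so that Proposition~\ref{prop:key}(2) holds for $h=0$ and all $k\in I$. Next choose $m$ large enough for that statement, and also for Proposition~\ref{prop:key}(1) applied to $r^{(-t)}$. Finally, let $s$ be large. By \eqref{eq:approx} and Proposition~\ref{prop:key}(1), the second map in
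\[
Kh^0\big(r(2k)_m\big)\xrightarrow{\ \tau^t\ }Kh^0\big(r(2k)_m^{(-t)}\big)\xleftarrow{\ \tau^{s+t}\ }Kh^0\big(r(2k)_m^{(s)}\big)
\]
is injective for all $k\in I$, and its image is the space of stable classes. This space contains the image of the first map. Hence $(\tau^{s+t})^{-1}\tau^t$ is well defined. By \eqref{eq:natural}, it commutes with $b,\psi_0,\psi_1$ and fixes $1\in Kh(\emptyset)$. It follows from (S2) that $\emptyset=0$ in the skein lasagna module of the trace of the framed link $r_m^{(s)}\subset S^3$.

But for large $s$ this trace embeds in a connected sum of copies of $\CP$. Indeed, $r_m$ bounds generically immersed disks in the complementary ball of $S^4$. Blowing up the double points makes the disks disjoint and embedded, and blowing up further points raises their framings to any sufficiently large values. Applying $\varepsilon_0$ to each summand shows that $\emptyset\ne0$ in the trace, a contradiction.\qed

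\section{The upper bound}\label{sec:upper}
We prove Theorem~\ref{thm:upper}. The double $\widehat N$ is a homotopy $4$-sphere. It is obtained from $N=N_1\cup(\text{$2$-handles along }r)$ by attaching a $0$-framed $2$-handle along a meridian of each $r_i$, followed by $3$- and $4$-handles \cite[Section~4.6]{GS}. The core of the $i$-th meridional handle and a meridian disk of $r_i$ form an embedded sphere $S_i$, isotopic to the double of the $i$-th cocore of $N$. As before, we arrange \eqref{eq:lk}.

Since $\widehat N$ is simply connected, the core graph of $N_1$ is isotopic to a standard graph in a ball. So we can enlarge $N_1$ to a $4$-ball $B\subset\widehat N$ by canceling handles $\Delta_j\times D^2$, and we use $B$ to define the unlink $U$. We may assume that the cores of the $2$-handles of $\widehat N$ meet these canceling handles in fibers.

Let $x\in\Sk(\widehat N)$ be the class of a filling with homogeneous labels. We must show that $x\in\kk\cdot\emptyset$.\smallskip

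\textbf{Step 1}: Represent $x$ by a stable class.

Push the filling off the $3$- and $4$-handles. By (S2), we may assume that it is a filling $\sigma$ of $N_1$, capped off by parallel cores. The boundary of $\sigma$ is null-homologous in $N_1$, so by \eqref{eq:lk} it has equally many copies of $r_i$ with each orientation. After braiding the copies, it consists of a cable $\Lambda=r(2k)$ together with some belts $\beta^l$. Using $\psi_1$, we may assume that every $k_i$ is positive.

The bidegree $(h,q)$ of $z_m(\sigma)$ does not depend on $m$. Fix $u$ as in Proposition~\ref{prop:key}(3). By (S2), replacing $\sigma$ by $\nu^u\sigma$ does not change $x$. After this replacement, $z_m(\sigma)$ is stable for all large $m$.

Now evaluate the part of the filling that lies in $B$. It is the union of $\sigma$ with some fibers, and it gives a class
\[
z\in Kh(\Lambda\cup J).
\]
Here $J$ is an unlink, made of the belts and the boundaries of the fibers, and we regard its components as thin. By Lemma~\ref{lem:fibers}, $z$ is the image of $z_m(\sigma)$ for large $m$ under local maps away from the cable boxes. Hence $z$ is stable.\smallskip

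\textbf{Step 2}: Represent $x$ by cables of immersed spheres.

Let $S\subset\widehat N$ be an embedded surface isotopic to a union of oriented parallel copies of the $S_i$, possibly with dots. Let $R=R_1\cup\dots\cup R_g$ be a generically immersed union of spheres transverse to $S$. We consider the fillings obtained as follows.
\begin{itemize}
\item Remove one small \textit{special} ball centered on each $R_i$. Remove small \textit{ordinary} balls centered at all double points of $R\cup S$, and at finitely many other points of $R$.
\item Choose a normal framing on the rest of $R$, and replace $R_i$ by $2k_i$ alternately oriented parallel copies.
\item Label each special ball by a stable class. Label each ordinary ball by a class of bidegree $(0,n)$, where $n$ is the number of components of its input link.
\end{itemize}
Let $V(R,S)\subset\Sk(\widehat N)$ be the span of all such fillings. Twist maps and crossing change maps are examples of ordinary balls. We claim that $x$ is a sum of elements of such spaces.

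Keeping $J$ fixed, we can obtain $r$ from an unlink split from $J$ by isotopies and crossing changes, each involving $r$. The corresponding maps are onto on stable classes. So $z$ is the image of a stable class on the split union of $J$ with cables of $g$ framed unknots. By the K\"unneth formula, such a class is a sum of tensor products of a class in $Kh(J)$ with one stable class for each unknot. The latter are the labels of the special balls. The space $Kh(J)$ is spanned by the standard disks bounded by $J$, with dots.

These disks fill the punctures that $B$ made in the parallel cores, and they cap off the belts. The cores of the meridional handles thereby close up to a surface $S$ as above. The cores of the handle attached along $r_i$, together with the trace of the homotopy of $r_i$, close up to the cable of an immersed sphere $R_i$.

Some components of $J$ form parallel bundles belonging to the cable of an $R_i$. We pass $r$ through all strands of such a bundle consecutively. The composite is a local map of degree $(0,0)$, so it is one ordinary ball at a double point of $R$. Finally, slide any dots on the cable of $R_i$ into its special ball, where they preserve stability. This proves the claim.\smallskip

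\textbf{Step 3}: The space $V(R,S)$ depends only on the regular homotopy class of $R$.

A generic regular homotopy of $R$ changes $R\cup S$ by ambient isotopies, finger moves and Whitney moves \cite[Chapter~1]{FQ}. Each move involves at least one sheet of $R$. It takes place in a ball $B'$ whose boundary meets $R\cup S$ in a two-component unlink. Inside $B'$, it exchanges two disjoint standard disks with two disks meeting in a canceling pair of points. We may assume that $B'$ misses the special balls and the dots.

Take a filling on one side of the move. Every stable class is the image of a stable class under the twist map. So we may extract arbitrarily many twist maps from the special balls, and slide them along $R$ onto the sheets of $R$ in $B'$. The link on $\partial B'$ is then a cable of an unlink whose thick components have very negative framings.

Let $n$ be the number of components of this cable. By the degree condition on ordinary labels, the part of the filling inside $B'$ evaluates to a class of bidegree $(0,n)$. By \eqref{eq:center}, \eqref{eq:approx} and the K\"unneth formula, the Khovanov homology in this bidegree is one-dimensional.

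It therefore suffices to show that each of the two local pictures admits ordinary balls that give a nonzero evaluation with these boundary framings. View an evaluation as a morphism $F^f\sqcup F^{f'}\to1\sqcup1$, where $f,f'$ are large and the twisting on a thin strand is trivial. For the disjoint disks, use a composite of twist maps. For the intersecting disks, use a crossing change map, then the map for the reverse crossing change, and then twist maps. By Lemma~\ref{lem:flex}, both composites become equivalences after a projector is attached to each thick bundle. The resulting complexes are not contractible, so both composites are nonzero. Hence the move does not change $V(R,S)$.

Since $\pi_2(\widehat N)=0$, the immersion $R$ is regularly homotopic to one contained in a small ball disjoint from $S$. Its cable then evaluates to a scalar. We conclude that $V(R,S)$ is contained in the span of the class of $S$.\smallskip

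\textbf{Step 4}: Evaluate the spheres $S_i$.

The class of $S$ lies in the image of
\[
\iota\colon\Sk\Big(\bigsqcup_iS_i\times D^2\Big)=\kk[A_{i,0}^{\pm1},A_{i,1}:1\le i\le g]\longrightarrow\Sk(\widehat N).
\]
The manifold $\widehat N$ is obtained from the double $\#^g(S^1\times S^3)$ of $N_1$ by surgery on the loops $r_i$, and the $S_i\times D^2$ are the pieces glued in. The $j$-th sphere $\mathrm{pt}\times S^3$ gives a punctured $3$-sphere in their exterior. Its boundary consists of oriented parallel copies of the $S_i$, and by \eqref{eq:lk} the algebraic number of copies of $S_i$ is $\delta_{ij}$.

Tube these boundary spheres together inside the punctured $3$-sphere. The result is a $2$-sphere that bounds a $3$-ball disjoint from the interiors of the $S_i\times D^2$. Thus adding it to a filling $y$ of $\bigsqcup_iS_i\times D^2$ gives $\pm\iota(y)$ if it is dotted, and $0$ if it is not.

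Now cut the tubes. For the dotted sphere, only the term with a dot on every boundary sphere survives, and by (S3) it equals $\pm A_{j,0}$. For the undotted sphere, we get the sum of the terms with exactly one undotted boundary sphere. By (S3) this sum equals
\[
\pm A_{j,0}\sum_i\delta_{ij}A_{i,1}A_{i,0}^{-1}=\pm A_{j,1}.
\]
Hence $\iota(A_{j,0}y)=\pm\iota(y)$ and $\iota(A_{j,1}y)=0$ for all $y$ and $j$. The image of $\iota$ is therefore spanned by $\iota(1)=\emptyset$. Together with Steps~2 and~3, this shows that $x\in\kk\cdot\emptyset$, proving Theorem~\ref{thm:upper}.\qed

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Turning the handle decomposition upside down if necessary, we may assume that $X$ has no $3$-handles. Then $X$ has a single $4$-handle, and its complement $N$ is a contractible $2$-handlebody with double $X\#-X$. Theorem~\ref{thm:lower}, applied to $\pm N$, shows that $\emptyset$ is nonzero in both $\Sk(X)$ and $\Sk(-X)$. By (S1) and Theorem~\ref{thm:upper},
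\[
\Sk(X)\otimes\Sk(-X)\cong\Sk(X\#-X)
\]
has dimension at most one. So each factor is one-dimensional and is generated by $\emptyset$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (1) follows from Theorem~\ref{thm:main} and (S1). For (2), cap off the trace by $\natural^g(S^1\times B^3)$ to obtain a homotopy $4$-sphere $X$ without $1$-handles. The cap is isotopic to a standard $1$-handlebody in a ball. So the trace is diffeomorphic to $X\#\natural^g(S^2\times D^2)$, and (1) applies.
\end{proof}

\section{Generalizations}\label{sec:general}
We mention two extensions of Theorem~\ref{thm:main} and one limitation.

First, by (S1), the homotopy $4$-spheres with one-dimensional skein lasagna module are closed under connected sums and under passing to connected summands. Over $\Q$ they are also closed under Gluck twists \cite{RSWWZ}. So the conclusion of Theorem~\ref{thm:main} holds over $\Q$ for every homotopy sphere obtained from geometrically simply connected ones by these operations.

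Second, Theorem~\ref{thm:upper} does not require $\partial N$ to be a sphere. The skein lasagna module of the homotopy $4$-sphere associated with any balanced presentation of the trivial group is therefore $\kk$ or $0$. It is $\kk$ whenever the presentation is realized by a $2$-handlebody with boundary $S^3$.

Finally, we do not prove Theorem~\ref{thm:main} for a homotopy $4$-sphere that requires both $1$- and $3$-handles, should one exist. The $2$-skeleton of such a sphere has more $2$-handles than $1$-handles. Then \eqref{eq:lk} cannot be arranged, and the proof of Lemma~\ref{lem:finite} gives no control over the cables of the extra attaching circles.

\end{document}
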